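\documentclass[12pt]{article}
\usepackage{theorem}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
{\theorembodyfont{\rm}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
}

\def\ra{\rightarrow}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cA{{\cal A}}
\def\cG{{\cal G}}
\def\cO{{\cal O}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\ff{{\mathfrak f}}
\def\fp{{\mathfrak p}}
\def\Ga{{\Gamma}}
\def\Sha{{\rm Sha}}
\def\Frob{{\rm Frob}}
\def\Pb{{\overline{P}}}
\def\qed{\hfill$\Box$\medskip}

\title{Tate--Shafarevich groups in \\ pencils of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $k$ be a number field and $A$ an abelian variety over $k(t)$.
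For a finite extension $K/k$ and almost all $t\in K$, the fiber $A_t$
is an abelian variety over $K$, with Tate--Shafarevich group $\Sha(A_t/K)$.
A subset of $K$ has {\em positive density} if its proportion among the
elements of height at most $Q$ stays bounded away from zero as $Q\ra\infty$.
Does $\Sha(A_t/K)$ contain an element of a prescribed order $n$ for a set of
$t$ of positive density?

Behavior of this kind is predicted by Delaunay's heuristics \cite{Del}, and
for quadratic twists it is conjectured by Bhargava, Klagsbrun, Lemke Oliver and
Shnidman \cite{BKLS}. The available results rely on descent. They concern small
primes, or require special isogenies. We answer the question
{\em potentially}, that is, after one finite extension of the ground field,
for every $n$ and every elliptic surface over $\P^1$ of nonnegative Kodaira dimension.

\begin{thm}\label{thm:elliptic}
Let $E$ be an elliptic curve over $k(t)$ and $p_g$ the geometric genus
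of the associated elliptic surface. For every $n\ge 2$ there is a finite
extension $K/k$ such that the set of $t\in K$ with
$$
(\Z/n\Z)^{2p_g}\subset \Sha(E_t/K)
$$
has positive density.
\end{thm}

This applies, for instance, to all Jacobian elliptic K3 surfaces. There are no
assumptions on torsion, isogenies or singular fibers, and we do not assume
finiteness of $\Sha$. In higher dimensions $p_g$ is replaced by the following
invariant.

\begin{defn}
Let $X\ra\P^1$ be a smooth projective model of $A$. We denote by $h(A)$ the
dimension of the space of regular $2$-forms on $X$ whose restriction to a
general fiber is zero.
\end{defn}

\begin{thm}\label{thm:main}
Let $A$ be an abelian variety over $k(t)$. For every $n\ge 2$ there is a finite
extension $K/k$ such that the set of $t\in K$ with
$$
(\Z/n\Z)^{2h(A)}\subset \Sha(A_t/K)
$$
has positive density.
\end{thm}

Call $A$ {\em non-constant} if $A_{\bar k(t)}$ does not come from an abelian
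variety over $\bar k$. Such an $A$ may be isotrivial. Since $h(A)$ can be
increased by base change, we obtain a statement about all non-constant pencils.

\begin{thm}\label{thm:all}
Let $A$ be a non-constant abelian variety over $k(t)$ and $G$ a finite abelian
group. There is a finite extension $K/k$ such that $G$ embeds into
$\Sha(A_t/K)$ for infinitely many $t\in K$.
\end{thm}

\begin{cor}\label{cor:twists}
Let $A_0$ be a nonzero abelian variety over $k$ and $G$ a finite abelian group.
There is a finite extension $K/k$ such that $G$ embeds into the
Tate--Shafarevich group of the quadratic twist of $(A_0)_K$ by $u$,
for infinitely many $u\in K^*/K^{*2}$.
\end{cor}

Over an arbitrary base we have:

\begin{thm}\label{thm:closed}
Let $B$ be a variety of positive dimension over $k$, let $A\ra B$ be an abelian
scheme of positive relative dimension and let $G$ be a finite abelian group.
The closed points $b\in B$ such that $G$ embeds into $\Sha(A_b/k(b))$
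are Zariski dense.
\end{thm}

\begin{rem}
The field $K$ depends on $n$ (or on $G$), and we do not settle the question over a
prescribed field such as $\Q$. For rational elliptic surfaces, which include the
family of all quadratic twists of an elliptic curve, we get infinitely many fibers
but not positive density. In particular, the conjecture of \cite{BKLS} is not
proved here.
\end{rem}

Large Tate--Shafarevich groups were first constructed by Cassels \cite{Ca}.
For arbitrary primes there are two kinds of earlier results. Kloosterman
\cite{Kl} and Matsuno \cite{Ma} construct special elliptic curves over suitable
number fields. Clark and Sharif \cite{CS}, Creutz \cite{Cr}, and Ouyang and Xie
\cite{OX} fix one abelian variety and vary the field, with good control of
its degree. In our setting the family is prescribed, and a single field has to
serve for a positive proportion of its members. We know of no earlier theorem of
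this type that applies to all primes. For a recent approach to quadratic
twists through visibility, see \cite{Sh}.

Our elements of $\Sha(A_t/K)$ are specializations of torsors over $\P^1_K$.
Colliot-Th\'el\`ene and Poonen \cite{CTP} constructed particular algebraic
families of nonzero elements of $\Sha$. The problem of showing that a torsor
stays nontrivial under specialization was raised by Graber, Harris, Mazur and
Starr \cite{GHMS}. We will divide the cocycles defining our torsors, an
operation that Bogomolov and Tschinkel \cite{BT} applied to elliptic K3 surfaces
in order to produce rational points.

Here is an outline. Take cocycles of order $m$ for $A$ and for its dual,
both defined over $K$. Divide the first by $m$ over $\bar k$. The failure of the
result to be defined over $K$, paired with the second cocycle, is an abelian
character $\chi$ of the Galois group of $K$. In Section 2 we use Hodge--Tate
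theory to show that there are many nontrivial characters of this kind.
In Section 3 we prove that if the first torsor has a $K$-point above $t$,
then $\chi$ vanishes on the denominator ideal of $t$. This amounts to
evaluating the Cassels--Tate pairing in its \'etale form
(cf.\ \cite{Mi}, II.5) by an Artin symbol; for governing fields of this pairing
in families of quadratic twists at the prime $2$, see \cite{Sm}.
In Section 4 we count the $t$ whose denominator lies in a given ray class.
No information on the ranks of the fibers is needed.

\section{Abelian fibrations}

In this section we construct the cocycles and the characters attached to them.

\subsection{Generalities}

Write $P=\P^1_k$, $\Pb=\P^1_{\bar k}$ and $\Ga_K={\rm Gal}(\bar k/K)$.
Let $j:U\ra P$ be a nonempty affine open subset over which $A$ has good
reduction. Choose a smooth projective model $\pi:X\ra P$ which is an abelian
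scheme over $U$. By Hodge theory, for every $u\in U$ the kernels of
$$
H^0(X,\Omega^2)\ra H^0(X_u,\Omega^2)
\quad\mbox{and}\quad
H^2(X,\cO)\ra H^2(X_u,\cO),
$$
computed over $\C$, both have dimension $h=h(A)$. For an elliptic curve $h=p_g$,
so Theorem \ref{thm:elliptic} is a special case of Theorem \ref{thm:main}.

In proving Theorem \ref{thm:main} we may enlarge $k$ and translate the
coordinate $t$. Thus we assume that {\em $k$ is totally imaginary and $0\in U$}.

\medskip

Let $A'$ be the dual of $A$, and let $\cA,\cA'$ be the identity components of the
N\'eron models of $A,A'$ over $P$. On a smooth commutative group scheme
with connected fibers, multiplication by an invertible integer $m$ is \'etale and
surjective. Hence $\cA[m]$ is a separated \'etale group scheme, and we have an exact
sequence of \'etale sheaves
\begin{equation}\label{eq:div}
0\ra \cA[m]\ra\cA[m^2]\stackrel{m}{\ra}\cA[m]\ra 0.
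\end{equation}
Its connecting homomorphisms, and those of its pullbacks, are denoted by $\delta$.
Since $\cA[m]\times_P\cA'[m]$ is normal and $\mu_m$ is finite, the Weil pairing
extends to a pairing $\cA[m]\times_P\cA'[m]\ra\mu_m$.

\medskip

We will use \'etale cohomology of pairs. For a morphism $Z\ra Y$ and a sheaf $F$
on $Y$, let $H^i(Y,Z;F)$ be the cohomology of
$$
{\rm Cone}\bigl(R\Ga(Y,F)\ra R\Ga(Z,F)\bigr)[-1].
$$
These groups are functorial for commutative squares, and there are products
$H^i(Y,F)\times H^{i'}(Y,Z;F')\ra H^{i+i'}(Y,Z;F\otimes F')$.
If a closed subset $\Sigma\subset Y$ does not meet the image of $Z$,
there is an exact sequence
\begin{equation}\label{eq:loc}
H^{i-1}(Y\setminus\Sigma,Z;F)\stackrel{\partial}{\ra}
H^i_\Sigma(Y,F)\ra H^i(Y,Z;F).
\end{equation}
In particular, if $m$ is invertible on $Y$, a Cartier divisor $D$ whose support
misses the image of $Z$ has a class $[D]\in H^2(Y,Z;\mu_m)$.

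\subsection{Cocycles}

Put
$$
M_m=H^1(\Pb,0;\cA[m]),\qquad M'_m=H^1(\Pb,0;\cA'[m]).
$$
These finite $\Ga_k$-modules classify torsors with a trivialization at $0$.
A section of $\cA[m]$ over $\Pb$ which vanishes at $0$ vanishes identically, so
$H^0(\Pb,0;\cA[m])=0$. Therefore (\ref{eq:div}) gives an exact sequence
\begin{equation}\label{eq:M}
0\ra M_m\stackrel{\iota}{\ra}M_{m^2}\ra M_m,
\end{equation}
and the Hochschild--Serre spectral sequence gives, for every finite $K/k$,
\begin{equation}\label{eq:descent}
H^1(P_K,0;\cA[m])=M_m^{\Ga_K}.
\end{equation}
The same holds for $\cA'$.

For a prime $\ell$ let $T_\ell=\varprojlim M_{\ell^e}$ and
$T'_\ell=\varprojlim M'_{\ell^e}$. These are finitely generated $\Z_\ell$-modules,
and they are torsion free by the vanishing of $H^0$. The complex
$R\Ga(\Pb,0;\mu_m)$ has cohomology only in degree $2$, where it is $\Z/m\Z$,
generated by $[\infty]$. The cup product thus defines a pairing
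$$
\langle\ ,\ \rangle:T_\ell\times T'_\ell\ra\Z_\ell .
$$

The $\ell^e$-torsion of the N\'eron model is $j_*A[\ell^e]$
(\cite{ST}, Lemma 2), and the component groups are finite. Forgetting the
trivialization at $0$, we therefore get surjections
$$
T_\ell\otimes\Q_\ell\ra V_\ell:=H^1(\Pb,j_*V_\ell A),\qquad
T'_\ell\otimes\Q_\ell\ra V'_\ell:=H^1(\Pb,j_*V_\ell A').
$$
Our pairing is the pullback of the cup product
$V_\ell\times V'_\ell\ra\Q_\ell$, which is perfect by Poincar\'e duality
(\cite{De}, 2.12).

\subsection{The Galois action}

\begin{lm}\label{lm:sen}
The Lie algebra of the image of $\Ga_k$ in ${\rm GL}(V_\ell)$ contains an
endomorphism of rank at least $2h$.
\end{lm}

{\em Proof.}
Let $N$ be the kernel of $H^2(X_{\bar k},\Q_\ell)\ra H^2((X_0)_{\bar k},\Q_\ell)$,
and let $R^i$ be the restriction of $R^i\pi_*\Q_\ell$ to $U$. Restriction to
$\pi^{-1}(U)$ and the Leray spectral sequence give an equivariant map
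$$
N\ra H^1(U_{\bar k},R^1).
$$
Its kernel $N_0$ is spanned by classes of components of the fibers outside $U$.
By the decomposition theorem \cite{BBD}, over $\bar k$ the complex $R\pi_*\Q_\ell$
is the direct sum of the $j_*R^i[-i]$ and of a complex with finite support.
Hence the image of $N$ is $H^1(\Pb,j_*R^1)$. A polarization identifies
$R^1(1)$ with $V_\ell A$, so that
$$
V_\ell\simeq (N/N_0)(1).
$$

Restrict to a decomposition group at a place above $\ell$. The Hodge--Tate
decomposition of the cohomology of smooth projective varieties \cite{Fa} is
functorial. It shows that $N(1)$ is Hodge--Tate with weights in $\{-1,0,1\}$,
and that $-1$ and $1$ both have multiplicity $h$. Since $N_0(1)$ has weight $0$,
the same is true of $V_\ell$.

By Sen's theorem (\cite{Sen}, Theorem 1), the endomorphism of
$V_\ell\otimes\C_\ell$ which acts on each Hodge--Tate summand by its weight belongs
to the $\C_\ell$-span of the Lie algebra of the Galois image. It has rank $2h$.
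Having rank at least $2h$ is a Zariski open condition, so it also holds at some
$\Q_\ell$-point of the Lie algebra.
\qed

Now fix $n\ge2$ and put
$$
\Lambda=\prod_{\ell\mid n}\Z_\ell,\qquad
T=\prod_{\ell\mid n}T_\ell,\qquad T'=\prod_{\ell\mid n}T'_\ell .
$$
From here on $m$ is an integer with the same prime divisors as $n$.
We write $x_m\in M_m$ for the image of $x\in T$, and similarly for $T'$.

\begin{prop}\label{prop:sigma}
There exist such an integer $m$ and an element $\sigma\in\Ga_k$, acting trivially
on $T/mT$ and $T'/mT'$, with the following property. If
$$
T^\circ=\Bigl\{x\in T\ :\
\Bigl\langle\frac{\sigma x-x}{m},y\Bigr\rangle\in m\Lambda
\ \mbox{ for all }y\in T'\Bigr\},
$$
then $T/T^\circ$ contains $(\Z/n\Z)^{2h}$.
\end{prop}

{\em Proof.}
For $\ell\mid n$ let ${\mathfrak g}_\ell$ be the Lie algebra of the image of $\Ga_k$
in ${\rm GL}(T_\ell\oplus T'_\ell)$. It maps onto the Lie algebra of
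Lemma \ref{lm:sen}. Hence the elements having rank at least $2h$ on $V_\ell$ form a
dense open subset of ${\mathfrak g}_\ell$.

Take a sufficiently small open subgroup $\Ga^\circ\subset\Ga_k$. It acts trivially
modulo $\ell^2$ on each $T_\ell\oplus T'_\ell$, and the maps
$\log:\Ga^\circ\ra{\mathfrak g}_\ell$ are continuous and open. The preimages of the
above subsets are dense and open in $\Ga^\circ$, so they have a common element
$\gamma$. Let $\Theta$ be the logarithm of $\gamma$, acting on $T\oplus T'$.

Since $V_\ell\times V'_\ell\ra\Q_\ell$ is perfect, the bilinear form
$\langle\Theta x,y\rangle$ on $T_\ell\times T'_\ell$ has rank at least $2h$.
Choose a power $c$ of $n$ such that, for every $\ell\mid n$, at least $2h$ of the
elementary divisors of this form divide $c$. Put $m=cn$ and $\sigma=\gamma^m$.
As $\Theta$ is divisible by $\ell^2$ at each $\ell$, all $\Theta^i/i!$ are integral, and
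$$
\sigma=\exp(m\Theta)\equiv 1+m\Theta \pmod{m^2}.
$$
Thus $\sigma$ is trivial modulo $m$, and $T^\circ$ is the left kernel of
$\langle\Theta x,y\rangle$ modulo $m$. The assertion follows from the choice of $c$.
\qed

\subsection{Characters}

Fix $m$ and $\sigma$ as in Proposition \ref{prop:sigma}. Let $K$ be the fixed field of
the kernel of the action of $\Ga_k$ on $T/mT\oplus T'/mT'$. This will be the field of
Theorem \ref{thm:main}. Note that $\sigma\in\Ga_K$.

By (\ref{eq:descent}), for $x\in T$ and $y\in T'$ we may regard $x_m$ and $y_m$ as
classes on the pair $(P_K,0)$. Cup product with $[\infty]$ is an isomorphism
$$
H^1(K,\Z/m\Z)\simeq H^3(P_K,0;\mu_m).
$$

\begin{defn}
Let $\chi_{x,y}:\Ga_K\ra\Z/m\Z$ be the character determined by
\begin{equation}\label{eq:chi}
\delta(x_m)\cup y_m=\chi_{x,y}\cup[\infty].
\end{equation}
It depends only on $x$ and $y$ modulo $m$.
\end{defn}

\begin{prop}\label{prop:chi}
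For all $\tau\in\Ga_K$ we have
$$
\chi_{x,y}(\tau)\equiv\pm\Bigl\langle\frac{\tau x-x}{m},y\Bigr\rangle\pmod m .
$$
In particular, $T^\circ$ consists of those $x$ for which $\chi_{x,y}(\sigma)=0$
for all $y$.
\end{prop}

{\em Proof.}
Put $z(\tau)=(\tau x-x)/m\in T$. In (\ref{eq:M}) the element $x_{m^2}$ lifts $x_m$, and
$$
\tau x_{m^2}-x_{m^2}=m\cdot z(\tau)_{m^2}=\iota\bigl(z(\tau)_m\bigr).
$$
We claim that $\delta(x_m)$ is, up to sign, the image of the cocycle
$\tau\mapsto z(\tau)_m$ under the edge map
$H^1(K,M_m)\ra H^2(P_K,0;\cA[m])$.

Indeed, applying $R\Ga(\Pb,0;-)$ to (\ref{eq:div}) we get an exact sequence
$$
0\ra C'\ra C\ra C''\ra0
$$
of complexes of discrete $\Ga_K$-modules, without cohomology in degrees $\le0$.
It contains the exact sequence formed by the canonical truncations of $C'$ and $C$ in
degrees $\le1$ and by the image of the latter in $C''$. These three complexes
have cohomology only in degree $1$, equal to $M_m$, $M_{m^2}$ and
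$M_{m^2}/\iota M_m$. The claim follows from the naturality of connecting maps in
Galois hypercohomology.

The Hochschild--Serre spectral sequence is compatible with cup products. We have
represented $\delta(x_m)$ in $E_2^{1,1}$, and $y_m$ lies in $E_2^{0,1}$.
Their product in $E_2^{1,2}=H^1(K,\Z/m\Z)$ is $\tau\mapsto\pm z(\tau)_m\cup y_m$.
\qed

\section{Specialization}

\subsection{Torsors over rings of $S$-integers}

Let $S$ be a finite set of finite places of $K$ containing the divisors of $m$. Put
$$
Y={\rm Spec}\,\cO_{K,S},\qquad Z=\coprod_{v\in S}{\rm Spec}\,K_v .
$$
For a closed point $v\in Y$ let $\cO_v^h$ be the henselization of its local ring and
$K_v^h$ the fraction field of $\cO_v^h$. If $\cG$ is a smooth commutative group scheme
over $Y$ with connected fibers, then Lang's theorem and Hensel's lemma give
\begin{equation}\label{eq:lang}
H^1(\cO_v^h,\cG)=0 .
\end{equation}

Let $\cG,\cG'$ be two such group schemes whose generic fibers are dual abelian
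varieties. As before, the Weil pairing extends to $\cG[m]\times_Y\cG'[m]$.
We do not require $\cG$ and $\cG'$ to be open subschemes of the N\'eron models.

\begin{lm}\label{lm:vanish}
Suppose that $a\in H^1(Y,\cG[m])$ has trivial image in $H^1(K,\cG_K)$. Then
$\delta(a)\cup b=0$ in $H^3(Y,Z;\mu_m)$ for every $b\in H^1(Y,Z;\cG'[m])$.
\end{lm}

{\em Proof.}
Denote by $\kappa$ the connecting maps of the Kummer sequence
$$
0\ra\cG[m]\ra\cG\stackrel{m}{\ra}\cG\ra0
$$
and of its analogue for $\cG'$. If $\alpha\in H^1(Y,\cG)$ is the image of $a$, then
$\delta(a)=\kappa(\alpha)$.

The class $\alpha$ vanishes outside a finite set $\Sigma$ of closed points, so it is
the sum of the images of classes $\alpha_v\in H^1_v(Y,\cG)$, $v\in\Sigma$.
By excision and (\ref{eq:lang}), $\alpha_v=\partial p_v$ for some $p_v\in\cG(K_v^h)$.
Again by (\ref{eq:lang}), the restriction of $b$ to $\cO_v^h$ equals $\kappa(q_v)$ for
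some $q_v\in\cG'(\cO_v^h)$. Thus $\delta(a)\cup b$ is the sum of the images of
$$
\kappa(\alpha_v)\cup b=\pm\,\partial\bigl(\kappa(p_v)\cup\kappa(q_v)\bigr)
\in H^3_v(Y,\mu_m).
$$
The class $\kappa(p_v)\cup\kappa(q_v)$ lies in ${\rm Br}(K_v^h)[m]={\rm Br}(K_v)[m]$.
It is zero, because the local Kummer images of dual abelian varieties are orthogonal
(Tate's local duality, \cite{Mi}, I.3).
\qed

A class $\chi\in H^1(Y,\Z/m\Z)$ is a character of $\Ga_K$ unramified outside $S$.
For an ideal $\fa=\prod\fp_v^{n_v}$ prime to $S$ we put
$\chi(\fa)=\sum n_v\chi(\Frob_v)$. We also regard $\fa$ as a divisor on $Y$.

\begin{lm}\label{lm:recip}
If $\chi\cup[\fa]=0$ in $H^3(Y,Z;\mu_m)$, then $\chi(\fa)=0$.
\end{lm}

{\em Proof.}
Let $\Sigma$ be the support of $\fa$. By (\ref{eq:loc}) there is a class
$\beta\in H^2(Y\setminus\Sigma,Z;\mu_m)$ whose boundary at each $v\in\Sigma$ is
$n_v\chi\cup[v]$. Up to a sign independent of $v$, this is also the boundary of
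$n_v\chi\cup(\varpi_v)\in H^2(K_v^h,\mu_m)$, where $\varpi_v$ is a uniformizer.
The boundary map on $H^2(K_v^h,\mu_m)$ is injective, since $H^2(\cO_v^h,\mu_m)=0$.

Hence the image of $\beta$ in ${\rm Br}(K)$ has invariant $\pm n_v\chi(\Frob_v)/m$ at
$v\in\Sigma$. It is trivial at the places of $S$, because $\beta$ is a relative class.
It is unramified at the other finite places, and $K$ has no real places.
The sum of the local invariants of a Brauer class is zero, which proves the lemma.
\qed

\subsection{The specialization map}

For $t\in K$ let
$$
\fa_t=\prod_{v(t)<0}\fp_v^{-v(t)}
$$
be its denominator ideal. For a nonzero ideal $\ff\subset\cO_K$ we write
$t\equiv0\bmod\ff$ if $v(t)\ge v(\ff)$ for all $v\mid\ff$.

\begin{prop}\label{prop:spec}
There is a nonzero ideal $\ff\subset\cO_K$, divisible by the conductors of all
$\chi_{x,y}$, with the following property. Every $t\in K$ with $t\equiv0\bmod\ff$ lies
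in $U$, and there is a homomorphism
$$
{\rm sp}_t:T/mT\ra\Sha(A_t/K)
$$
such that ${\rm sp}_t(x)=0$ implies $\chi_{x,y}(\fa_t)=0$ for all $y\in T'$.
\end{prop}

{\em Proof.}
For large $S$, the group schemes $\cA_K$ and $\cA'_K$ extend to smooth separated
commutative group schemes with connected fibers over $\P^1_Y$. We keep the same
notation for them. The sequence (\ref{eq:div}) and the Weil pairing extend too.

Consider affine \'etale neighborhoods $W\ra U_K\setminus\{\infty\}$ of $0$, each with a
marked $K$-point above $0$. Their limit is the henselization of $P_K$ at $0$, which has
the same cohomology as its closed point. Hence, for each sheaf $F$ that we are using,
$$
H^i(P_K,0;F)=\varinjlim_{S,W}H^i(\P^1_Y,W;F),
$$
compatibly with cup products and connecting maps.

The groups $T/mT$ and $T'/mT'$ are finite. So we can fix $S$ and $W$ for which
$x\mapsto x_m$ and $y\mapsto y_m$ come from homomorphisms
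$$
a:T/mT\ra H^1(\P^1_Y,W;\cA[m]),\qquad
b:T'/mT'\ra H^1(\P^1_Y,W;\cA'[m]),
$$
all $\chi_{x,y}$ are unramified outside $S$, and all identities (\ref{eq:chi})
hold already in $H^3(\P^1_Y,W;\mu_m)$:
\begin{equation}\label{eq:spread}
\delta(a(x))\cup b(y)=\chi_{x,y}\cup[\infty].
\end{equation}

By the implicit function theorem, the image of $W(K_v)$ contains a $v$-adic
neighborhood of $0$. Choose $\ff$ with support $S$, divisible by the conductors of the
$\chi_{x,y}$, and such that every $t\equiv0\bmod\ff$ lifts to $W(K_v)$ for all $v\in S$.
Such a $t$ lies in $U$. It extends to a section $Y\ra\P^1_Y$, and together with the
local lifts it defines a morphism of pairs
$$
t:(Y,Z)\ra(\P^1_Y,W).
$$
Put $\cG=t^*\cA$ and $\cG'=t^*\cA'$. Their generic fibers are $A_t$ and its dual.

Let ${\rm sp}_t(x)$ be the image of $t^*a(x)\in H^1(Y,Z;\cG[m])$ in $H^1(K,A_t)$.
It is trivial at the places of $S$, since it comes from a relative class. It is trivial
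at the remaining finite places by (\ref{eq:lang}). The infinite places are complex.
Therefore ${\rm sp}_t(x)\in\Sha(A_t/K)$.

The pullback of the divisor $\infty$ along $t$ is $\fa_t$, so (\ref{eq:spread}) gives
$$
\delta(t^*a(x))\cup t^*b(y)=\chi_{x,y}\cup[\fa_t]
\quad\mbox{in } H^3(Y,Z;\mu_m).
$$
If ${\rm sp}_t(x)=0$, the left side vanishes by Lemma \ref{lm:vanish}.
Then $\chi_{x,y}(\fa_t)=0$ by Lemma \ref{lm:recip}.
\qed

\section{Fibers with large Tate--Shafarevich group}

\subsection{Denominators}

Let $D=[K:\Q]$ and let $H_K$ be the multiplicative height relative to $K$.
By Schanuel's theorem \cite{Sch}, the number of $t\in K$ with $H_K(t)\le Q$ is
asymptotic to a positive constant times $Q^2$.

\begin{lm}\label{lm:count}
For every ray class modulo $\ff$, the set of $t\equiv0\bmod\ff$ such that $\fa_t$
lies in this class has positive density.
\end{lm}

{\em Proof.}
Choose an integral ideal $\fb$, prime to $\ff$, in the inverse class.
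For a real number $r\ra\infty$ consider the pairs $(u,w)$ with
$$
u\in\fb\ff,\qquad w\in\fb,\qquad w\equiv1\bmod\ff,
$$
and with $|u|\le r$ and $r/2\le|w|\le r$ in every complex embedding.
Their number is asymptotic to a positive constant times $r^{2D}$.

We want in addition that $u\cO_K+w\cO_K=\fb$. This means that $u,w$ do not both lie in
$\fp\fb$, for any prime $\fp$. The condition is automatic for $\fp\mid\ff$.
Every other prime removes a proportion $({\rm N}\fp)^{-2}$ of the pairs, and finitely
many such conditions are asymptotically independent. A prime which removes any pair
satisfies ${\rm N}\fp\le r^D$, as $w\ne0$, and it removes $O(r^{2D}/({\rm N}\fp)^2)$
pairs, uniformly in $\fp$. Hence the proportion of remaining pairs tends to
$\prod_{\fp\nmid\ff}(1-({\rm N}\fp)^{-2})>0$.

For a remaining pair, $t=u/w$ satisfies $t\equiv0\bmod\ff$ and $H_K(t)\le r^D$, and
$\fa_t=w\fb^{-1}$ lies in the required class. Two pairs with the same $t$ differ by a
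unit all of whose absolute values lie in $[1/2,2]$, and there are finitely many such
units. So we obtain $\gg r^{2D}$ elements of height at most $r^D$.
\qed

{\em Proof of Theorem \ref{thm:main}.}
Let $L/K$ be the finite abelian extension cut out by the characters $\chi_{x,y}$.
Its conductor divides the ideal $\ff$ of Proposition \ref{prop:spec}. By class field
theory there is a ray class modulo $\ff$ with Artin symbol $\sigma|_L$.
By Lemma \ref{lm:count}, the elements $t\equiv0\bmod\ff$ with $\fa_t$ in this class form
a set of positive density.

For each of them $\chi_{x,y}(\fa_t)=\chi_{x,y}(\sigma)$ for all $x,y$.
Propositions \ref{prop:spec} and \ref{prop:chi} show that
$$
\ker({\rm sp}_t)\subset T^\circ/mT .
$$
Thus the finite group ${\rm im}({\rm sp}_t)\subset\Sha(A_t/K)$ surjects onto
$T/T^\circ$. A quotient of a finite abelian group is isomorphic to one of its subgroups,
and $T/T^\circ$ contains $(\Z/n\Z)^{2h}$ by Proposition \ref{prop:sigma}.
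\qed

\subsection{Base change}

We now drop the normalizations of Section 2, so $k$ is any number field.
For $d\ge2$ choose a map $\varphi_d:\P^1\ra\P^1$ of degree $d$ over $k$, totally ramified
above two points of $U(k)$ and unramified elsewhere.

\begin{lm}\label{lm:growth}
If $A$ is non-constant, then $h(\varphi_d^*A)\ge d-1$.
\end{lm}

{\em Proof.}
We work over $\C$. Let $g=\dim A$. The sheaf ${\cal L}=R^1\pi_*\cO_X$ has rank $g$, and
the Leray spectral sequence gives
$$
h^0(\P^1,{\cal L})=h^1(X,\cO_X),\qquad h^1(\P^1,{\cal L})\le h(A).
$$
The group $H^1(X,\Q)$ injects into the monodromy invariants of $H^1(X_u,\Q)$, for
$u\in U$. The monodromy is nontrivial, since otherwise $A$ would be constant by the
theorem of the fixed part. Hence $h^0(\P^1,{\cal L})<g$, and ${\cal L}$ has a direct
summand $\cO(-e)$ with $e\ge1$.

The pullback of $X$ along $\varphi_d$ is smooth, because $\varphi_d$ is \'etale above
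the complement of $U$. By flat base change, its sheaf $R^1\pi_*\cO$ is
$\varphi_d^*{\cal L}$. Therefore $h(\varphi_d^*A)\ge h^1(\P^1,\cO(-de))\ge d-1$.
\qed

{\em Proof of Theorem \ref{thm:all}.}
Choose $n\ge2$ and $d\ge3$ such that $G$ embeds into $(\Z/n\Z)^{2(d-1)}$.
Theorem \ref{thm:main}, applied to $\varphi_d^*A$, gives a field $K$ and infinitely many
$s\in K$ such that $G$ embeds into $\Sha(A_{\varphi_d(s)}/K)$.
\qed

{\em Proof of Corollary \ref{cor:twists}.}
Apply the preceding proof to the quadratic twist of $A_0$ by $t$. It is non-constant, and
we can take $U=\P^1\setminus\{0,\infty\}$. The function $\varphi_d$ has $d$ simple zeros
and $d$ simple poles. So for each $u\in K^*$ the curve $uw^2=\varphi_d(s)$ has genus
$d-1\ge2$, and it has finitely many $K$-points by Faltings's theorem. The infinitely many
values $\varphi_d(s)$ therefore lie in infinitely many square classes.
\qed

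{\em Proof of Theorem \ref{thm:closed}.}
It is enough to find one such point on a smooth connected curve $C$ contained in a given
nonempty open subset of $B$. Replacing $k$ by the field of constants of $C$ changes
neither the closed points of $C$ nor their residue fields. So we may assume that $C$ is
geometrically connected.

Choose a rational function $\psi$ of degree at least $2$ on $C$, and let $A_1$ be the Weil
restriction of $A_{k(C)}$ to $k(t)$ along $\psi$. The first cohomology of a general fiber
of $A_1$ is a direct sum indexed by a fiber of $\psi$, and the monodromy permutes the
summands transitively. Thus $A_1$ is non-constant. Take $U$ so small that $\psi$ is
finite \'etale above $U$, with $\psi^{-1}(U)\subset C$. For large $d$,
Theorem \ref{thm:main} and Lemma \ref{lm:growth} give a field $K$ and a set of $s\in K$
of positive density such that $t=\varphi_d(s)$ lies in $U$ and
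$$
G\subset\Sha((A_1)_t/K).
$$

We discard two sets of density zero. First, the fiber product of $\psi$ and $\varphi_d$ is
geometrically irreducible, since $\varphi_d$ is totally ramified above a point where
$\psi$ is unramified. The $s\in K$ for which $\psi^{-1}(t)$ is reducible over $K$
therefore form a thin set, and thin sets have density zero (\cite{Se}, Chapters 9 and 13).

Second, suppose that $t$ does not generate $K$ over $k$. Then
$\varphi_d(\tau_1s)=\varphi_d(\tau_2s)$ for two distinct $k$-embeddings
$\tau_1,\tau_2:K\ra\bar k$. If $H_K(s)\le Q$, we can write $s=u/w$ with $u,w\in\cO_K$ of
size $O(Q^{1/D})$ in all embeddings, where $D=[K:\Q]$. The equality above is a nontrivial
polynomial condition on $(u,w)\in\cO_K^2\simeq\Z^{2D}$. It holds for only
$O(Q^{2-1/D})$ pairs.

For any remaining $s$, the element $t$ defines a closed point of $\P^1_k$ with residue
field $K$, whose preimage in $C$ is a single closed point $b$. The abelian variety
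$(A_1)_t$ is the Weil restriction of $A_b$ from $k(b)$ to $K$. By Shapiro's lemma,
$\Sha(A_b/k(b))\simeq\Sha((A_1)_t/K)$, and this group contains $G$.
\qed

\end{document}
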